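\documentclass[12pt,twoside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{times}
\usepackage{hyperref}

\newcommand{\dbar}{\ensuremath{\overline\partial}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[A conjecture of Greene and Wu]{A counterexample to a conjecture of Greene and Wu on the Bergman metric}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract} In every dimension $n\geq 8$ we construct a complete simply connected K\"ahler manifold with sectional curvature at most $-1$ whose Bergman metric dominates no positive multiple of the K\"ahler metric. This disproves the conjecture of Greene and Wu that their pointwise estimates need no lower curvature bound.
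\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be an $n$-dimensional \emph{K\"ahler--Hadamard manifold}, that is, a complete simply connected K\"ahler manifold with sectional curvature $\sec\leq 0$. Let $r$ be the distance to a fixed point. The \emph{Bergman kernel form} and the \emph{Bergman metric} of $X$ are
\begin{equation}\label{eq:K}
{\rm K}(x):=\sup_{F} \frac{i^{n^2}F(x)\wedge\overline{F(x)}}{\int_X i^{n^2}F\wedge \bar F}, \qquad \beta:=i\partial\dbar\log {\rm K},
\end{equation}
where $F$ runs over the nonzero $L^2$ holomorphic $n$-forms. In \cite[Theorem H]{GW} Greene and Wu showed that for some constant $c>0$
\begin{align}
\label{eq:GW1} \beta&\geq c\,\omega && \text{if $-b\leq \sec\leq -a$,}\\
\label{eq:GW2} \beta&\geq \frac{c\,\omega}{1+r^2} && \text{if $-b/r^2\leq \sec\leq -a/r^2$ outside a compact set,}
\end{align}
where $a,b>0$. They conjectured that the lower bounds for the curvature can be dropped (see also the introduction of \cite{CZ}). Chen--Zhang \cite{CZ} confirmed the main consequence of this conjecture: the upper curvature bounds alone make $\beta$ complete and give lower bounds for the Bergman distance. In the pinched case Wu--Yau \cite{WY} proved that $\omega$, $\beta$, the Kobayashi--Royden metric and the K\"ahler--Einstein metric are all equivalent. As far as we know, the pointwise estimates \eqref{eq:GW1} and \eqref{eq:GW2} have remained open without the lower curvature bounds. We show that both are false, and we give an explicit substitute.

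\medskip

\noindent
\textbf{Theorem A.} \emph{Let $n\geq 8$ and $0<\alpha<(n-7)/4$. There is a bounded domain $X\subset\mathbb C^n$, diffeomorphic to $\mathbb R^{2n}$, with a complete real analytic K\"ahler metric $\omega$ such that $\sec\leq -1$ and the following holds. There are a constant $C$, numbers $\Lambda_k\to\infty$, points $x_k\in X$ and nonzero vectors $v_k\in T^{1,0}_{x_k}X$ with
$$
\sec\geq-\Lambda_k \ \text{ on } B(x_k,1), \qquad r(x_k)\leq C\log \Lambda_k, \qquad |v_k|^2_\beta\leq \Lambda_k^{-\alpha}\,|v_k|^2_\omega .
$$
In particular, neither $\beta\geq c\,\omega$ nor $\beta\geq c\,\omega/(1+r^2)$ holds for any $c>0$.}

\medskip

\noindent
\textbf{Theorem B.} \emph{Let $(X,\omega)$ be an $n$-dimensional K\"ahler--Hadamard manifold with $\sec\leq-1$. Then
\begin{equation}\label{eq:B1}
\frac{{\rm K}}{\omega^n/n!}\ \beta\geq \frac{(n+1)!}{2\,(4\pi)^n}\ \omega .
\end{equation}
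If moreover $\sec\geq-\Lambda$ on $B(x,1)$, then at $x$ we have}
\begin{equation}\label{eq:B2}
\beta\geq \frac{n+1}{2\,(4e\Lambda)^n}\ \omega .
\end{equation}

\medskip

\noindent
\textbf{Remark.} \emph{Thus the loss is at most a power of $\Lambda$, and for $n\geq 8$ the best exponent lies between $(n-7)/4$ and $n$. For $n=1$, the Ahlfors--Schwarz lemma gives $\beta\geq\omega$ whenever $\sec\leq-1$, and \eqref{eq:B1} is an equality for the Poincar\'e disc. Our construction leaves the dimensions $2\leq n\leq 7$ open.}

\medskip

\noindent
\textbf{Remark.} \emph{Theorem A also shows that the Wu--Yau equivalence of the invariant metrics needs the lower curvature bound. Indeed, $\sec\leq -1$ implies that the bisectional curvature is at most $-1$. By the Schwarz lemma \cite{Y}, the Kobayashi--Royden metric and every complete K\"ahler metric with Ricci curvature bounded below then dominate a positive multiple of $\omega$. On our domain $\beta$ therefore dominates no positive multiple of any of these metrics. Since $\beta$ is complete by \cite{CZ}, its own Ricci curvature is unbounded below.}

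\medskip

On general pseudoconvex domains it has long been known that the Bergman and Kobayashi metrics need not be comparable \cite{DF, DFH}. In negative curvature, the closest results are two recent preprints of OpenAI. They announce a negatively pinched threefold without bounded holomorphic coordinates \cite{O1} and, in a sufficiently large dimension, a K\"ahler--Hadamard manifold with $\sec\leq-1$ and no nonconstant bounded holomorphic function \cite{O2}. Those statements concern the Carath\'eodory metric, which bounds $\beta$ only from below, and we do not use them.

Our metric comes from applying Calabi's ansatz \cite{C} twice. The first step gives a nonpositively curved metric on
$$
N=\Big\{(z,w)\in\mathbb C^m\times\mathbb C^2: \ |w|^4\prod_{j=1}^m(1+|z_j|^2)<1\Big\}
$$
which has almost Euclidean growth along $\{w=0\}$. The second step adds one variable and makes the curvature at most $-1$. Integrating over $w$, as in the Forelli--Rudin construction \cite{L}, one finds that the value of a holomorphic function at $w=0$ is governed by the weight $\prod(1+|z_j|^2)^{-1}$, and its $w$-derivative by $\prod(1+|z_j|^2)^{-3/2}$. At scale $R$, the half-integer exponent makes $\beta$ lose a factor of about $R^{1/2}$ for each of the $m$ variables, while $\omega$ loses a factor of about $R^2$ only once. So the conjecture fails as soon as $m\geq5$.

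Theorem B is a quantitative form of the Greene--Wu estimate. Its proof combines Hessian comparison with a sharp $L^2$ extension theorem, a technique used by Wang \cite{W} for the Bergman kernel of a positive line bundle.

\section{Curvature of a K\"ahler potential}

For $\omega=i\sum g_{a\bar b}\,dz_a\wedge d\bar z_b$ and a $(1,0)$-vector $v$ we write $|v|^2_\omega=\sum g_{a\bar b}v_a\bar v_b$. The real vector $v+\bar v$ has squared Riemannian length $2|v|^2_\omega$.

\begin{definition} Let $\omega=i\partial\dbar\Phi$ be a K\"ahler form. Put
$$
Q_{a\bar bc\bar d}:=\Phi_{a\bar bc\bar d}-\sum g^{\bar q p}\,\Phi_{ac\bar q}\,\Phi_{p\bar b\bar d},
$$
which is the negative of the curvature tensor. For a $(1,0)$-vector $v$ and a Hermitian matrix $A$ put
$$
Q(v):=\sum Q_{a\bar bc\bar d}\,v_a\bar v_bv_c\bar v_d, \qquad Q[A]:=\sum Q_{a\bar bc\bar d}\,A_{ab}A_{cd}.
$$
\end{definition}

By the K\"ahler symmetries, in any linear coordinates on the tangent space one obtains $Q[A]$ from $Q(v)$ by the substitution
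\begin{equation}\label{eq:polar}
v_a\bar v_bv_c\bar v_d\ \longmapsto\ \tfrac12\,(A_{ab}A_{cd}+A_{ad}A_{cb}).
\end{equation}
For real vectors $V_1=u+\bar u$ and $V_2=v+\bar v$, decomposing the Riemann tensor into types gives the standard formula
\begin{equation}\label{eq:sec}
\sec(V_1,V_2)\,|V_1\wedge V_2|^2=-Q[A], \qquad A_{ab}:=i\,(u_a\bar v_b-v_a\bar u_b).
\end{equation}
These matrices satisfy
\begin{equation}\label{eq:minor}
|A_{ab}|^2-A_{aa}A_{bb}=|u_av_b-u_bv_a|^2\geq0.
\end{equation}

We compute $Q$ from Taylor series. Denote by $\Phi^{(p,q)}$ the part of bidegree $(p,q)$ in the series of $\Phi$ at the origin. If $\Phi^{(1,1)}=\sum g_a|v_a|^2$ and $\Phi^{(2,1)}=\sum \bar v_aP_a(v)$, then the definition reads
\begin{equation}\label{eq:taylor}
Q(v)=4\,\Phi^{(2,2)}(v)-4\sum_a |P_a(v)|^2/g_a .
\end{equation}
Terms with $p\geq3$ or $q\geq 3$ play no role here, and we indicate them by dots. For example, $\Phi=-\log(1-|v|^2)$ gives $Q(v)=2|v|^4$. This is the complex hyperbolic metric, with $-2\leq\sec\leq-1/2$.

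The next lemma, a special case of Calabi's ansatz, turns nonpositive curvature into negative curvature.

\begin{lemma}\label{le:siegel} Let $(N,i\partial\dbar U)$ be a complete K\"ahler manifold with $U$ real analytic and $-\kappa\leq\sec\leq0$. Put
$$
H(z_0,p):={\rm Re}\,z_0-U(p), \qquad X:=\{H>0\}\subset\mathbb C\times N, \qquad \omega:=-\tfrac12\, i\partial\dbar\log H .
$$
Then $\omega$ is a complete K\"ahler metric on $X$, $|d\log H|\leq 2$ and
$$
-4-2\kappa H\leq\sec\leq-1 .
$$
\end{lemma}

\begin{proof} Let $\pi:X\to N$ be the projection. We have
\begin{equation}\label{eq:omega}
2\omega=\frac{\pi^*(i\partial\dbar U)}{H}+\frac{i\partial H\wedge\dbar H}{H^2}, \qquad \partial H=\tfrac12\,dz_0-\partial U.
\end{equation}
So $\omega$ is K\"ahler and $|d\log H|\leq2$. Along a curve of finite length $\log H$ is bounded. By \eqref{eq:omega} the projected curve then has finite length, so it stays in a compact subset of $N$, and the last term in \eqref{eq:omega} shows that $z_0$ is bounded. Thus $\omega$ is complete.

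Fix a point of $X$ and let $H_0$ be the value of $H$ there. In suitably scaled K\"ahler normal coordinates $p$ on $N$ we have
$$
U={\rm Re}\,f(p)+H_0|p|^2+\tfrac14\,Q_N(p)+\cdots
$$
with $f$ holomorphic. Define a coordinate $\zeta$, vanishing at our point, by $z_0-f(p)=H_0(1+2\zeta)+iy$, where $y$ is a real constant. Then
$$
-\log (H/H_0)=-\log\big(|1+\zeta|^2-|\zeta|^2-|p|^2\big)+\frac{Q_N(p)}{4H_0}+\cdots .
$$
Up to a pluriharmonic function, the first term on the right is the complex hyperbolic potential in the coordinates $(\zeta,p)/(1+\zeta)$. Hence the metric $2\omega$ has
$$
Q(v)=2\,|v|^4_{2\omega}+Q_N(\pi_*v)/H_0 .
$$
Apply \eqref{eq:sec} to a $2\omega$-orthonormal pair $V_1,V_2$. The first term contributes a number in $[-2,-1/2]$ to the sectional curvature. Since $|\pi_*V_j|^2\leq H_0$ by \eqref{eq:omega}, the second contributes a number in $[-\kappa H_0,0]$. Passing from $2\omega$ to $\omega$ doubles the curvature.
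\end{proof}

\section{A nonpositively curved Hartogs domain}

Fix an integer $m\geq1$ and $0<\varepsilon\leq1$, and put
$$
C_0:=m+21, \qquad \lambda:=32\,C_0^3/\varepsilon^2 .
$$
For $\xi\in\mathbb C$ let
$$
\rho:=\sqrt{1+|\xi|^2}, \qquad \theta:=(\log\rho)_{\xi\bar\xi}=\frac1{2\rho^4}, \qquad h:=\lambda\,(1+\rho)^\varepsilon .
$$
Then $h\geq\lambda\geq1>\theta$, and differentiation gives
\begin{equation}\label{eq:deriv}
|(\log h)_\xi|\leq\frac1\rho, \qquad (\log h)_{\xi\bar\xi}=\frac{\varepsilon}{4\rho^3}, \qquad |(\log\theta)_\xi|\leq\frac2\rho, \qquad (\log\theta)_{\xi\bar\xi}=-\frac2{\rho^4}.
\end{equation}
Let $\psi$ be the radial solution of $\psi_{\xi\bar\xi}=h$ with $\psi(0)=0$. If $h$ and $\psi$ are viewed as functions of $x=|\xi|^2$, then $d\psi/dx$ is the mean of $h$ over $[0,x]$. So $\psi$ is real analytic, increases with $|\xi|$ and satisfies
\begin{equation}\label{eq:psi}
|\xi|^2\leq\psi(\xi)\leq h(\xi)\,|\xi|^2 .
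\end{equation}

\begin{proposition}\label{pr:N} Put $\phi(z):=\sum_{j=1}^m\log\rho(z_j)$ and
$$
N:=\{(z,w)\in\mathbb C^m\times\mathbb C^2: |w|^2e^{\phi(z)}<1\}, \qquad U:=\sum_{j=1}^m\psi(z_j)-\log\big(1-|w|^2e^{\phi}\big).
$$
Then $i\partial\dbar U$ is a complete K\"ahler metric on $N$ with $-\kappa\leq\sec\leq0$ for some constant $\kappa$.
\end{proposition}

\begin{proof} Write $G:=-\log(1-|w|^2e^\phi)$.

\medskip

\emph{Step 1: the Taylor series.} Fix a point of $N$. Let $t\in[0,1)$ be the value of $|w|^2e^\phi$ there and put $T:=1/(1-t)$. With $T$ held constant, consider the function
$$
g:=h+(T-1)\,\theta
$$
of $\xi$. We write $g'=g_\xi$ and $g''=g_{\xi\bar\xi}$, and likewise for $h$ and $\theta$. A subscript $j$ means evaluation at the $j$-th coordinate of our point.

Translate $z$ so that the point lies over $z=0$. Let $2\,{\rm Re}f$, with $f$ holomorphic, be the sum of the terms of bidegrees $(p,0)$ and $(0,p)$, $p\geq0$, in the series of $\phi$. Replacing $w$ by $e^fw$ and $\phi$ by $\phi-2\,{\rm Re}f$ does not change $G$, and gives
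$$
\phi=q+\sum_j\Big({\rm Re}\,(\theta_j'z_j^2\bar z_j)+\tfrac14\,\theta_j''|z_j|^4\Big)+\cdots, \qquad q:=\sum_j\theta_j|z_j|^2 .
$$
After a unitary change of $w$, the point has $w=(\sqrt t,0)$. An automorphism of the unit ball of $\mathbb C^2$ now gives coordinates $\zeta=(\zeta_1,\zeta_2)$, centered at this point, with
$$
1-|w|^2=\frac{1-|\zeta|^2}{T\,|1+\ell|^2}, \qquad \ell:=\sqrt t\,\zeta_1 .
$$
Since $1-|w|^2e^\phi=e^\phi\big(1-|w|^2-(1-e^{-\phi})\big)$, up to a pluriharmonic function $G$ equals
$$
-\phi-\log(1-S)=-\phi+S+\tfrac12S^2+\cdots, \qquad S:=|\zeta|^2+T\,|1+\ell|^2\,(1-e^{-\phi}).
$$
Here $1-e^{-\phi}=\phi-q^2/2+\cdots$. Adding $\sum\psi(z_j)$ and collecting bidegrees, we find
\begin{align*}
U^{(1,1)}&=|\zeta|^2+\sum_j g_j|z_j|^2,\\
U^{(2,1)}&=\sum_j\bar z_j\Big(\tfrac12\,g_j'z_j^2+T\theta_j\,\ell z_j\Big),\\
U^{(2,2)}&=\tfrac12\big(|\zeta|^2+Tq\big)^2-\tfrac12\,Tq^2+T|\ell|^2q+\sum_j|z_j|^2\Big(\tfrac14\,g_j''|z_j|^2+T\,{\rm Re}\,(\theta_j'z_j\bar\ell)\Big).
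\end{align*}
The first line shows that $i\partial\dbar U>0$.

\medskip

\emph{Step 2: the curvature.} Put $s:=T\theta$ and use the linear coordinates
$$
v_0:=\zeta_1, \qquad v_j:=\sqrt{s_j}\,z_j \ \ (1\leq j\leq m), \qquad v_{m+1}:=\zeta_2 .
$$
Below, the indices $j,k$ run from $1$ to $m$, and $a,b$ run from $0$ to $m+1$. Formula \eqref{eq:taylor} gives
\begin{equation}\label{eq:Q}
\begin{split}
Q(v)={}&2\Big(\sum_a|v_a|^2\Big)^2-2(1-t)\Big(\sum_j|v_j|^2\Big)^2\\
&+\sum_j\Big(4c_j|v_0|^2|v_j|^2+d_j|v_j|^4+4|v_j|^2\,{\rm Re}\,(e_jv_j\bar v_0)\Big),
\end{split}
\end{equation}
where
$$
c_j:=t\Big(1-\frac {s_j}{g_j}\Big), \qquad d_j:=\frac1{s_j^2}\Big(g_j''-\frac{|g_j'|^2}{g_j}\Big), \qquad e_j:=\sqrt{\frac t{s_j}}\ \Big(\frac{\theta_j'}{\theta_j}-\frac{g_j'}{g_j}\Big).
$$
Since $g-s=h-\theta>0$, we have $0\leq c_j\leq t$. Since $g'/g$ is a convex combination of $h'/h$ and $\theta'/\theta$, \eqref{eq:deriv} implies
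\begin{equation}\label{eq:e}
|e_j|^2\leq \frac{9}{s_j\rho_j^2}.
\end{equation}
By \eqref{eq:deriv} we also have $s_j^2|d_j|\leq Cg_j$ for an absolute constant $C$. Now write $v_j=\sqrt{s_j/g_j}\,\hat z_j$, so that $(\hat z,\zeta)$ are orthonormal coordinates at our point. As $s_j\leq g_j$ and $g_j\geq1$, all coefficients of \eqref{eq:Q} in these coordinates are bounded independently of the point. Hence the curvature of $N$ is bounded.

\medskip

\emph{Step 3: reduction to one variable.} Let $A$ be a matrix as in \eqref{eq:sec}, written in the coordinates $v_a$, and put $y_a:=A_{aa}\in\mathbb R$. By \eqref{eq:polar} and \eqref{eq:Q},
\begin{align*}
Q[A]={}&\Big(\sum_ay_a\Big)^2+\sum_{a,b}|A_{ab}|^2-(1-t)\Big(\sum_jy_j\Big)^2-(1-t)\sum_{j,k}|A_{jk}|^2\\
&+\sum_j\Big(2c_j\big(y_0y_j+|A_{j0}|^2\big)+d_jy_j^2+4y_j\,{\rm Re}\,(e_jA_{j0})\Big).
\end{align*}
Discard the first square, the entries with an index $m+1$ and the terms $2c_j|A_{j0}|^2$, all of which are nonnegative. Using $(\sum y_j)^2\leq m\sum y_j^2$ we obtain
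\begin{align*}
Q[A]\geq{}& y_0^2+2y_0\sum_jc_jy_j+t\sum_{j\neq k}|A_{jk}|^2\\
&+\sum_j\Big(2|A_{j0}|^2+4y_j\,{\rm Re}\,(e_jA_{j0})\Big)+\sum_j\big(t-m(1-t)+d_j\big)\,y_j^2 .
\end{align*}
Because $0\leq c_jc_k\leq t$, inequality \eqref{eq:minor} gives $t|A_{jk}|^2\geq c_jc_k\,y_jy_k$. So the first line is at least
$$
\Big(y_0+\sum_jc_jy_j\Big)^2-\sum_jc_j^2y_j^2\ \geq\ -\sum_jc_j^2y_j^2 .
$$
Moreover $2|A_{j0}|^2+4y_j\,{\rm Re}\,(e_jA_{j0})\geq-2|e_j|^2y_j^2$. Therefore
$$
Q[A]\geq\sum_j\mu_j\,y_j^2, \qquad \mu_j:=1-c_j^2-\frac{m+1}T+d_j-2|e_j|^2 .
$$

\medskip

\emph{Step 4: $\mu_j\geq0$.} We omit the index $j$. Since $0\leq c\leq1-s/g$ and $g\leq h+s$, we have $1-c^2\geq s/(h+s)$. The Cauchy--Schwarz inequality gives
$$
\frac{|g'|^2}g\leq\frac{|h'|^2}h+(T-1)\frac{|\theta'|^2}\theta ,
$$
and so, by \eqref{eq:deriv},
$$
s^2d\geq h\,(\log h)_{\xi\bar\xi}+(T-1)\,\theta\,(\log\theta)_{\xi\bar\xi}\geq\frac{\varepsilon h}{4\rho^3}-\frac{2s}{\rho^2}.
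$$
Together with \eqref{eq:e} and $s^2/T=s\theta\leq s/\rho^2$, this yields
\begin{equation}\label{eq:mu}
s^2\mu\geq\frac{s^3}{h+s}+\frac{\varepsilon h}{4\rho^3}-\frac{C_0\,s}{\rho^2}.
\end{equation}
Put $\sigma:=\varepsilon/(4C_0\rho)\leq1$. If $s\leq\sigma h$, the second term on the right of \eqref{eq:mu} absorbs the third. If $s>\sigma h$, then the choice of $\lambda$ gives
$$
\frac{s^2}{h+s}\geq\frac{\sigma^2h}{1+\sigma}\geq\frac{\varepsilon^2\lambda}{32\,C_0^2\,\rho^2}=\frac{C_0}{\rho^2},
$$
so the first term absorbs the third. Thus $\mu\geq0$, and $\sec\leq0$ follows from \eqref{eq:sec}.

\medskip

\emph{Step 5: completeness.} The function $-e^{-G}=|w|^2e^\phi-1$ is plurisubharmonic, which means that $i\partial\dbar G\geq i\partial G\wedge\dbar G$. Hence
$$
i\partial\dbar U\geq i\partial\dbar|z|^2+i\partial G\wedge\dbar G .
$$
So the proper function $|z|+G$ on $N$ is Lipschitz, and the metric is complete.
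\end{proof}

\subsection{Proof of Theorem A}

Put $m:=n-3\geq5$. Since $\alpha<m/4-1$, we may fix $0<\varepsilon\leq1$ with
\begin{equation}\label{eq:eps}
\alpha<\frac m{4+2\varepsilon}-1 .
\end{equation}
Take $(N,U)$ from Proposition \ref{pr:N} and let
$$
X=\{(z_0,z,w)\in\mathbb C\times N: {\rm Re}\,z_0>U(z,w)\}\subset\mathbb C^n
$$
carry the metric $\omega$ of Lemma \ref{le:siegel}. Then $\omega$ is complete and real analytic, $\sec\leq-1$, and $X$ is diffeomorphic to $\mathbb R^{2n}$. By \eqref{eq:psi} and $\phi\geq 0$ we have $U\geq|z|^2+|w|^2$. So the Cayley transform maps $X$ biholomorphically onto a subdomain of the unit ball. We keep working in the unbounded model.

For $R\geq2$ put
$$
L:=4m\,\psi(R), \qquad x_R:=(L;\sqrt R,\dots,\sqrt R;0,0)\in X, \qquad v:=\partial/\partial w_1 .
$$
From now on $C$ denotes positive constants independent of $R$. By \eqref{eq:psi},
\begin{equation}\label{eq:L}
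R^2\leq L/4\leq CR^{2+\varepsilon}.
\end{equation}
Let $\|\cdot\|$ be the $L^2$ norm on $X$ for the Lebesgue measure $dV$. Bergman's extremal formula says that $|v|^2_\beta=J_1/J_0$ at $x_R$, where
$$
J_0:=\sup_{\|f\|\leq1}|f(x_R)|^2, \qquad J_1:=\sup_{\|f\|\leq1,\ f(x_R)=0}\Big|\frac{\partial f}{\partial w_1}(x_R)\Big|^2
$$
and $f$ is holomorphic on $X$. Note that the nonempty slices of $X$ with $(z_0,z)$ fixed are the balls
\begin{equation}\label{eq:slice}
|w|^2<e^{-\phi(z)}\big(1-e^{-H(z_0,z,0)}\big).
\end{equation}

\begin{lemma}\label{le:J0} $J_0\geq C^{-1}L^{-2}(\log L)^{-m}$.
\end{lemma}

\begin{proof} Take $f=(z_0+L)^{-2}$, so that $|f(x_R)|^2=(2L)^{-4}$. The ball \eqref{eq:slice} has volume at most $\frac{\pi^2}2e^{-2\phi}$, and ${\rm Re}\,z_0>|z|^2$ on $X$. Integrating first in $w$ and then in $z_0$, we get
$$
\|f\|^2\leq C\int_{\mathbb C^m}\frac{e^{-2\phi}\,dV}{(L+|z|^2)^2}\leq\frac C{L^2}\Big(\int_0^\infty\frac{dx}{(1+x)(1+x/L)^{2/m}}\Big)^m .
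$$
The last integral is at most $\log(1+L)+m/2$.
\end{proof}

\begin{lemma}\label{le:J1} $J_1\leq CL^{-2}$.
\end{lemma}

\begin{proof} We start in one variable. The monomials $\xi^k$ are orthogonal on the disc $|\xi|<R$ for the weight $\rho^{-3}$. Let $I_k$ be their squared norms. Then $I_0\geq C^{-1}$, and since $\rho\leq2R$ on the disc,
$$
I_k\geq\frac{\pi R^{2k-1}}{8(k+1)}.
$$
Hence
$$
\sum_{k\geq0}\frac{R^k}{I_k}\leq C+\frac8\pi\sum_{k\geq1}(k+1)R^{1-k}\leq C .
$$
By the Cauchy--Schwarz inequality, every holomorphic function $u$ on the disc satisfies
\begin{equation}\label{eq:one}
|u(\sqrt R)|^2\leq C\int_{|\xi|<R}|u|^2\rho^{-3}\,dV .
\end{equation}

Now let $f$ be holomorphic on $X$ and put $u(z_0,z):=\frac{\partial f}{\partial w_1}(z_0,z,0)$. On the polydisc
$$
D:=\{|z_0-L|<L/2, \ |z_1|<R,\dots,|z_m|<R\}
$$
we have $H(z_0,z,0)\geq L/4\geq1$. So over $D$ the slice \eqref{eq:slice} contains the ball $|w|^2<e^{-\phi}/2$. The monomials in $w$ are orthogonal on this ball, and $w_1$ has squared norm $\frac{\pi^2}{48}e^{-3\phi}$ there. Thus
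$$
\int_D|u|^2\prod_j\rho(z_j)^{-3}\,dV\leq C\,\|f\|^2 .
$$
Apply \eqref{eq:one} in each $z_j$ and the sub-mean value inequality in $z_0$. This gives
$$
|u(L,\sqrt R,\dots,\sqrt R)|^2\leq CL^{-2}\|f\|^2 . \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem A] The two lemmas give $|v|^2_\beta\leq C(\log L)^m$ at $x_R$. On the other hand $H(x_R)\leq L$, so by \eqref{eq:omega}
$$
|v|^2_\omega=\frac{e^{\phi}}{2H}(x_R)\geq\frac{R^{m/2}}{2L}.
$$
By \eqref{eq:L} and \eqref{eq:eps} it follows that
\begin{equation}\label{eq:ratio}
\frac{|v|^2_\beta}{|v|^2_\omega}\leq C\,L^{1-\frac m{4+2\varepsilon}}(\log L)^m=o(L^{-\alpha}), \qquad R\to\infty .
\end{equation}
Lemma \ref{le:siegel} gives $H\leq e^2L$ on $B(x_R,1)$, hence $\sec\geq-\Lambda$ on this ball with $\Lambda:=4+2\kappa e^2L$. For large $R$, the ratio in \eqref{eq:ratio} is at most $\Lambda^{-\alpha}$.

It remains to estimate $r(x_R)$. By \eqref{eq:omega}, the segment from $(1,0,0)$ to $(L,0,0)$ has length $\frac12\log L$. On the segment from $(L,0,0)$ to $x_R$ we have $H\geq3L/4$, so its length is at most
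$$
C\Big(\sqrt{R\,h(\sqrt R)/L}+\psi(\sqrt R)/L\Big)\leq C .
$$
Thus $r(x_R)\leq C\log\Lambda$. Letting $R$ run through the large integers completes the proof.
\end{proof}

\section{An explicit lower bound}

We use the following sharp form of the Ohsawa--Takegoshi theorem, in which $\mathcal I(\Psi)$ is the multiplier ideal sheaf. It is a consequence of the concavity theorem of Guan--Mi \cite{GM}; see also \cite{XZ}, and see \cite{BL, BZ} for earlier versions on domains.

\begin{theorem}\label{th:OT} Let $\Psi<0$ be a plurisubharmonic function on an $n$-dimensional Stein manifold $X$, let $\Psi(x)=-\infty$ and let $t>0$. For every $L^2$ holomorphic $n$-form $F_0$ on $\{\Psi<-t\}$ there is a holomorphic $n$-form $F$ on $X$ such that the coefficient of $F-F_0$ lies in $\mathcal I(\Psi)_x$ and
$$
\int_X i^{n^2}F\wedge\bar F\leq e^t\int_{\Psi<-t}i^{n^2}F_0\wedge\bar F_0 .
$$
\end{theorem}

\subsection{Proof of Theorem B}

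\begin{proof}[Proof of \eqref{eq:B1}] Fix $x\in X$ and let $r$ now be the distance to $x$. The Hessian comparison theorem \cite[Theorem A]{GW} gives
$$
\nabla^2r\,(V,V)\geq\coth r\,\big(|V|^2-dr(V)^2\big).
$$
It follows that $i\partial\dbar r^2\geq2\omega$, so $X$ is Stein. For $\gamma:=\log\tanh(r/2)$ it also follows that
$$
\nabla^2\gamma\,(V,V)\geq\frac{\coth r}{\sinh r}\,\big(|V|^2-2\,dr(V)^2\big).
$$
Adding these inequalities for $V$ and $JV$ shows that $\gamma$ is plurisubharmonic. Put $\Psi:=2(n+1)\gamma$. Then $\mathcal I(\Psi)_x$ is the square of the maximal ideal.

Choose coordinates centered at $x$ with $\omega=i\sum dz_j\wedge d\bar z_j$ at $x$, and write $dz=dz_1\wedge\dots\wedge dz_n$. Apply Theorem \ref{th:OT} on a small ball $B(x,\delta)$, for which $e^t=\tanh(\delta/2)^{-2n-2}$. The choice $F_0=dz$ shows that ${\rm K}(x)>0$. The choice $F_0=z_1\,dz$ gives a form $F=(z_1+O(|z|^2))\,dz$. To first order $B(x,\delta)$ is the ball $|z|^2<\delta^2/2$, so as $\delta\to0$
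$$
\int_Xi^{n^2}F\wedge\bar F\leq(1+o(1))\,\Big(\frac4{\delta^2}\Big)^{n+1}\frac{(2\pi)^n}{(n+1)!}\Big(\frac{\delta^2}2\Big)^{n+1}=\frac{2\,(4\pi)^n}{(n+1)!}+o(1).
$$
Bergman's extremal formula now gives \eqref{eq:B1} in the direction $\partial/\partial z_1$, and this direction is arbitrary.
\end{proof}

\begin{proof}[Proof of \eqref{eq:B2}] Note that $\Lambda\geq1$ and ${\rm Ric}\,\omega\geq-2n\Lambda\,\omega$ on $B(x,1)$. For a nonzero holomorphic $n$-form $F$ define $|F|^2$ by $i^{n^2}F\wedge\bar F=|F|^2\,\omega^n/n!$. Then $i\partial\dbar\log|F|^2\geq{\rm Ric}\,\omega$, so
$$
u:=|F|^2e^{n\Lambda r^2}
$$
is plurisubharmonic on $B(x,1)$. Since $\Delta r^2\geq4n$, Green's formula gives, for $\delta\leq1$,
$$
4n\int_{r<\delta}u\leq2\delta\int_{r=\delta}u+\int_{r<\delta}(r^2-\delta^2)\,\Delta u\leq2\delta\int_{r=\delta}u .
$$
Thus $\delta^{-2n}\int_{r<\delta}u$ is nondecreasing in $\delta$, which is the sub-mean value theorem of \cite{GW}. Taking $\delta^2=1/\Lambda$, we get
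$$
\frac{\pi^n}{n!\,\Lambda^n}\,|F(x)|^2\leq e^n\int_Xi^{n^2}F\wedge\bar F .
$$
So ${\rm K}/(\omega^n/n!)\leq n!\,(e\Lambda/\pi)^n$ at $x$, and \eqref{eq:B2} follows from \eqref{eq:B1}.
\end{proof}

\end{document}
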